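\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\qdim}{qdim}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\glob}{glob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\wt}{wt}

\title{Quantum dimensions for $C_2$-cofinite vertex operator algebras: Irrational case}
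\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The quantum dimensions of modules for any simple, self-dual, $C_2$-cofinite vertex operator algebra of CFT type are shown to exist and to equal the Frobenius--Perron dimensions. The leading asymptotic term of every character is then determined by means of the 2-permutation orbifold.
\end{abstract}

\section{Introduction}

This paper extends the theory of quantum dimensions to $C_2$-cofinite vertex operator algebras which need not be rational. In particular, we prove that quantum dimensions exist and are multiplicative under the fusion product, and we find the exact constant in Cardy's asymptotic formula. For rational vertex operator algebras whose nonvacuum irreducible modules have positive weights, these results follow from \cite{DJX}.

Let $V$ be a vertex operator algebra and $M$ a $V$-module with character $Z_M(\tau)$. The quantum dimension $\qdim_VM$ is the limit of $Z_M(iy)/Z_V(iy)$ as $y\to0^+$. It is computed from graded dimensions alone, so its multiplicativity is an effective tool for finding fusion rules \cite{DXY}. The proof in \cite{DJX} rests on the $S$-matrix and the Verlinde formula. If $V$ is only $C_2$-cofinite, the entries of the $S$-matrix are polynomials in $\tau$ \cite{Mi1}, and that proof does not even give the existence of the limit. The relation between characters and fusion in the irrational case has been investigated in \cite{CMW,BM,CG}, mainly for the singlet and triplet algebras and their higher rank analogues. The equality of quantum and Frobenius--Perron dimensions is one of the unproved hypotheses in Lentner's conditional proof of the logarithmic Kazhdan--Lusztig correspondence \cite{Le}. Another one, rigidity, has recently been established by McRae \cite{Mc2} for simple self-dual $C_2$-cofinite vertex operator algebras. To our knowledge the equality of dimensions has remained open.

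Call $V$ \emph{strongly finite} if it is simple, self-dual, $C_2$-cofinite and of CFT type. We prove that for every nonzero module $M$ of such an algebra,
\[
\qdim_VM=\FPdim M,\qquad
Z_M(iy)\sim\frac{\FPdim M}{\sqrt{\glob(V)}}\;e^{\pi\tilde c/12y}\quad(y\to0^+).
\]
Here $\tilde c$ is the effective central charge and $\glob(V)$ is the Frobenius--Perron dimension of the module category. No unitarity or condition on the lowest weights is assumed. The first formula does not use modular invariance, and it also holds for suitable tensor categories with finitely many irreducible objects over algebras which are not $C_2$-cofinite. The second formula gives a test for rationality in terms of the characters.

The main idea for the second formula comes from Dong, Xu and Yu \cite{DXY}. They regard $V_L\otimes V_L$ as an extension of its 2-permutation orbifold and obtain the quantum dimension $\sqrt{|L^\circ/L|}$ of the twisted sector by counting the global dimension. We carry out this count for $(V\otimes V)^{\Z_2}$, using projective covers to make up for the lack of semisimplicity. The result is a relation between $Z_V(\tau/2)$ and $Z_V(\tau)^2$ which fixes the constant. The count needs multiplicativity of quantum dimensions for the orbifold, and most of our work goes into proving this. We attach to an intertwining operator the average amount by which it shifts weights, and show that this average is superadditive under fusion up to a bounded error.

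Several ingredients have precedents elsewhere. Zero estimates by Wronskians and sums of weights of filtrations are borrowed from Diophantine approximation \cite{S,FW}. For conformal nets, the relation between permutation twisted sectors and the global index appears in \cite{KLX}, and the asymptotic formula under a modularity hypothesis in \cite{KL}. Rationality has been related to modular invariance of genus one traces in \cite{WY}.

In \S2 we fix notation and state the results that we quote. Weight shifts are studied in \S3. In \S4 we prove an inequality for characters and determine the quantum dimensions. The 2-permutation orbifold is treated in \S5. The asymptotic formula and its consequences are given in \S6.

\section{Preliminaries}

Throughout, $V\neq\C\mathbf 1$ is a simple self-dual vertex operator algebra of CFT type with central charge $c$. A \emph{module} is a generalized module $M=\bigoplus_{a\in\R}M_a$ of finite length, where the generalized $L(0)$-eigenspaces $M_a$ are finite dimensional and vanish for $a\ll0$. We write $M'$ for the contragredient module and put $M_{\le b}=\bigoplus_{a\le b}M_a$ and $\overline M=\prod_aM_a$. The multiplicity of an irreducible module $L$ in a composition series of $M$ is $[M:L]$. Intertwining operators may involve logarithms. They satisfy
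\begin{equation}\label{scale}
\cY(z^{L(0)}u,z)=z^{L(0)}\cY(u,1)z^{-L(0)}.
\end{equation}

\begin{definition}
Set $\chi_M(q)=\sum_a(\dim M_a)q^a$ and $Z_M(\tau)=\sum_a(\dim M_a)e^{2\pi i\tau(a-c/24)}$. The \emph{quantum dimension} of $M$ is
\[
\qdim_VM=\lim_{y\to0^+}\frac{Z_M(iy)}{Z_V(iy)}=\lim_{q\to1^-}\frac{\chi_M(q)}{\chi_V(q)},
\]
provided that the limit exists.
\end{definition}

\begin{definition}\label{tame}
Let $\cC$ be a full subcategory of modules which contains $V$ and is closed under finite direct sums, subquotients and contragredients. We call $\cC$ \emph{tame} if the following hold.

(1) For $M\in\cC$, the series $\chi_M(q)$ converges for $0<q<1$.

(2) $\cC$ has the braided tensor structure of \cite{HLZ}, and $\boxtimes$ is exact in each variable. We denote by $\cY_{M,N}$ the universal intertwining operator of type $\binom{M\boxtimes N}{M\ N}$. Its coefficients span $M\boxtimes N$.

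(3) Let $X,M,N\in\cC$ and $W=(X\boxtimes M)\boxtimes N$. For $\xi\in W'$, $u\in X$, $m\in M$ and $x\in N$, the series
\[
F(\xi,u,m,x;z)=\langle\xi,\cY_{X\boxtimes M,N}(\cY_{X,M}(u,z-1)m,1)x\rangle
\]
converges for $0<|z-1|<1$ and extends to a multivalued holomorphic function on $\C\setminus\{0,1\}$. Its continuation along any path ending in one of the regions below is given by the corresponding absolutely convergent series:
\begin{align}
&\langle\xi,\cY^0(m,1)\cY_{X,N}(u,z)x\rangle, &&0<|z|<1,\label{at0}\\
&\langle\xi,\cY^1(\cY_{X,M}(u,z-1)m,1)x\rangle, &&0<|z-1|<1,\label{at1}\\
&\langle\xi,\cY^\infty(u,z)\cY_{M,N}(m,1)x\rangle, &&|z|>1.\label{atinf}
\end{align}
The intertwining operators $\cY^0,\cY^1,\cY^\infty$ depend only on the path and on the branch of the logarithm, which may be chosen freely.
\end{definition}

Condition (3) is the convergence, associativity and commutativity of intertwining operators \cite{H1,HLZ}, with the inner operator normalized by the universal property. Each of the three series is a finite sum of terms $t^a(\log t)^jg(t)$, where $t$ is $z$, $z-1$ or $1/z$ and $g$ is holomorphic at $0$.

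Since $V\cong V'$ is simple, there is a surjection $N'\boxtimes N\to V$ for every nonzero $N\in\cC$. So for irreducible $L$ and $N$, the module $L$ is a quotient of $(L\boxtimes N')\boxtimes N$. Hence
\begin{equation}\label{trans}
[M\boxtimes N:L]\ne0\quad\text{for some irreducible }M.
\end{equation}
Suppose that $\cC$ has finitely many irreducible objects. By (\ref{trans}) and \cite[\S3.3]{EGNO}, its Grothendieck ring has a unique ring homomorphism to $\R$ which is positive on irreducible modules. This is the Frobenius--Perron dimension $\FPdim$. Its values on nonzero modules are algebraic integers $\ge1$.

We need the following known results.

\begin{theorem}\label{known}
Let $V$ be strongly finite.

(1) \cite{H2,HLZ,Mi1} Every grading-restricted generalized $V$-module has finite length and rational weights. There are finitely many irreducible modules $M^0=V,M^1,\dots,M^l$, and each $M^i$ has a projective cover $P^i$. The category $\cC_V$ of all modules has the braided tensor structure of \cite{HLZ} and satisfies Definition \ref{tame}(3).

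(2) \cite[Theorem 1.3]{Mc2} The category $\cC_V$ is rigid. In particular $\boxtimes$ is exact.

(3) \cite[\S5]{Mi1} The functions $Z_{M^i}$ are holomorphic on the upper half plane, and there are polynomials $S_{ij}(\tau)$ such that $Z_{M^i}(-1/\tau)=\sum_jS_{ij}(\tau)Z_{M^j}(\tau)$.
\end{theorem}

Thus $\cC_V$ is tame. Let $h_{\min}$ be the least weight occurring in the $M^i$, and set
\[
\tilde c=c-24h_{\min},\qquad \glob(V)=\sum_{i=0}^l\FPdim M^i\cdot\FPdim P^i.
\]

\section{Weight shifts of intertwining operators}

In this section $\cC$ is a tame category. We begin with some linear algebra.

An \emph{order function} on a finite dimensional space $H$ is a map $\nu:H\to\R\cup\{\infty\}$ such that every set $\{\nu\ge b\}$ is a subspace. A basis is \emph{adapted} to $\nu$ if it contains a basis of each of these subspaces. Let $\Sigma(H,\nu)$ be the maximum of $\sum_{e\in B}\nu(e)$ over all bases $B$ of $H$. Every adapted basis attains this maximum.

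\begin{lemma}\label{flags}
Let $\nu,\nu',\nu''$ be order functions on $H$.

(1) If $\nu\ge\nu'+\nu''-C$, then $\Sigma(H,\nu)\ge\Sigma(H,\nu')+\Sigma(H,\nu'')-C\dim H$.

(2) If $\pi:H\to\bar H$ is a linear surjection and $\bar\nu$ is an order function on $\bar H$ with $\bar\nu\circ\pi\ge\nu$, then $\Sigma(H,\nu)\le\Sigma(\ker\pi,\nu)+\Sigma(\bar H,\bar\nu)$.
\end{lemma}

\begin{proof}
Any two flags in $H$ have a common adapted basis. For (1), take a basis adapted to $\nu'$ and $\nu''$. For (2), take a basis adapted to $\nu$ which contains a basis of $\ker\pi$.
\end{proof}

Fix an irreducible module $N\in\cC$ of lowest weight $h$ and an integer $p\ge1$. Put
\[
E=N^{\oplus p},\qquad E(n)=E_{h+n},\qquad E^{\le n}=\bigoplus_{k=0}^nE(k),\qquad D_n=\dim E^{\le n}.
\]

\begin{definition}
Let $W\in\cC$ and let $\Phi:E\to\overline W$ be linear. For $x\in E$ let $\nu_\Phi(x)$ be the least $a$ such that $\Phi(x)$ has a nonzero component in $W_{h+a}$, with $\nu_\Phi(x)=\infty$ if $\Phi(x)=0$. For $0<q<1$ set
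\[
s_n(\Phi)=\Sigma(E^{\le n},\nu_\Phi)-\sum_{k=0}^nk\dim E(k),\qquad
\Delta_q(\Phi)=\frac{\sum_{n\ge0}s_n(\Phi)q^n}{\sum_{n\ge0}D_nq^n}.
\]
We call $\Delta_q(\Phi)$ the \emph{weight shift} of $\Phi$.
\end{definition}

The weights of $W$ are bounded below, so $s_n(\Phi)\ge-(n+C)D_n$ for some $C$. Hence $\Delta_q(\Phi)$ is well defined in $(-\infty,\infty]$, and the series may be rearranged freely. The inclusion $\iota:E\to\overline E$ has $s_n(\iota)=0$.

\begin{lemma}\label{shift}
(1) $q^{\Delta_q(\Phi)}\le\dfrac{\chi_W(q)}{p\,\chi_N(q)}$.

(2) Suppose that every matrix coefficient of $\Phi_\epsilon$ tends to that of $\Phi$ as $\epsilon\to0$. Then for each $n$ we have $s_n(\Phi_\epsilon)\le s_n(\Phi)$ for all small $\epsilon$.

(3) Every finite dimensional linear space of maps $E\to\overline W$ contains a map which minimizes all the $s_n$ simultaneously.
\end{lemma}

\begin{proof}
(1) We may assume that $\Delta_q(\Phi)<\infty$, so that $\Phi$ is injective. The lowest components of the nonzero vectors in $\Phi(E^{\le n})$ span a graded subspace of $W$ of dimension $D_n$, and these subspaces increase with $n$. Choose nested homogeneous bases of them, and lift them to nested bases $B_n$ of $E^{\le n}$. Each $B_n$ is adapted to $\nu_\Phi$. Put $\deg e=n$ for $e\in B_n\setminus B_{n-1}$. Then $s_n(\Phi)=\sum_{e\in B_n}(\nu_\Phi(e)-\deg e)$, and therefore
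\[
\Delta_q(\Phi)=\frac{\sum_e(\nu_\Phi(e)-\deg e)\,q^{\deg e}}{\sum_eq^{\deg e}}.
\]
Jensen's inequality for $a\mapsto q^a$ gives $q^{\Delta_q(\Phi)}\le\sum_eq^{\nu_\Phi(e)}/\sum_eq^{\deg e}$. The denominator is $pq^{-h}\chi_N(q)$. The numerator is at most $q^{-h}\chi_W(q)$, because the lowest components of the $\Phi(e)$ are linearly independent.

(2) Let $k_{n,b}(\Phi)$ be the dimension of the kernel of the truncated map $E^{\le n}\to W_{\le h+b}$. If $W_a=0$ for $a<h+b_0$, then
\[
\Sigma(E^{\le n},\nu_\Phi)=b_0D_n+\int_{b_0}^\infty k_{n,b}(\Phi)\,db.
\]
We may assume $s_n(\Phi)<\infty$, so that $k_{n,b_1}(\Phi)=0$ for some $b_1$. Only finitely many truncations occur for $b\le b_1$, and their ranks do not drop under a small perturbation. So $k_{n,b}(\Phi_\epsilon)\le k_{n,b}(\Phi)$ for all $b$ when $\epsilon$ is small.

(3) There are countably many truncations, and each has maximal rank on a nonempty Zariski open set. These open sets have a common point.
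\end{proof}

The next lemma is a form of the classical relation of Fuchs.

\begin{lemma}\label{fuchs}
Let $f\ne0$ be a multivalued holomorphic function on $\C\setminus\{0,1\}$ whose branches span a space of dimension at most $R$. Suppose that near each $P\in\{0,1,\infty\}$, with local coordinate $t$, every branch is a finite sum of terms $t^a(\log t)^jg(t)$ with $a\ge e_P$ and $g$ holomorphic at $0$. Then $e_0+e_1+e_\infty\le(R-1)/2$.
\end{lemma}

\begin{proof}
Let $w\neq0$ be the Wronskian, with respect to $d/dz$, of $r\le R$ branches forming a basis of their span. Monodromy acts on $w$ by scalars, so $w$ has the form $t^ag(t)$ near each $P$. Its orders at $0$, $1$ and $\infty$ are at least
\[
re_0-\binom r2,\qquad re_1-\binom r2,\qquad re_\infty+\binom r2,
\]
and its order at any other point is nonnegative. The orders are the residues of the rational differential $dw/w$, so their sum is zero. Thus $r(e_0+e_1+e_\infty)\le\binom r2$.
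\end{proof}

For $X\in\cC$ and $\bu=(u_1,\dots,u_p)\in X^p$ define
\[
\Phi_\bu:E\to\overline{X\boxtimes N},\qquad\Phi_\bu(x^1,\dots,x^p)=\sum_{j=1}^p\cY_{X,N}(u_j,1)x^j.
\]
In the rest of this section we fix $0\ne X\in\cC$, an irreducible $M\in\cC$ and a nonzero homogeneous $m\in M$, and we put $W=(X\boxtimes M)\boxtimes N$. The quantities $s_n$ and $\Delta_q$ of $\Phi_m=\cY_{M,N}(m,1)$ are taken with $p=1$. The map $\Phi_m^{\oplus p}$ on $E$ then has $s_n(\Phi_m^{\oplus p})=p\,s_n(\Phi_m)$.

Write $F(\xi,\bu,x;z)=\sum_jF(\xi,u_j,m,x^j;z)$ for $x\in E$. For $1<z_0<2$ define $\Psi_{\bu,z_0}:E\to\overline W$, using real logarithms, by
\[
\langle\xi,\Psi_{\bu,z_0}(x)\rangle=F(\xi,z_0^{L(0)}\bu,x;z_0).
\]

\begin{proposition}\label{twopoint}
For each $s\in\R$ there is a constant $C$ such that
\[
\sum_{k=0}^ns_k(\Psi_{\bu,z_0})\ge\sum_{k=0}^n\bigl(s_k(\Phi_\bu)+p\,s_k(\Phi_m)-CD_k\bigr)
\]
for all $n\ge0$, $\bu\in(X_{\le s})^p$ and $1<z_0<2$.
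\end{proposition}

\begin{proof}
Let $H_n$ be the space of polynomials
\[
\bx(t)=\sum_{i,j\ge0,\ i+j\le n}x_{ij}\,t^i,\qquad x_{ij}\in E(n-i-j).
\]
Put $x_{\bullet j}=\sum_ix_{ij}\in E^{\le n-j}$ and $x_{i\bullet}=\sum_jx_{ij}\in E^{\le n-i}$. Both $\bx\mapsto(x_{\bullet j})_j$ and $\bx\mapsto(x_{i\bullet})_i$ are isomorphisms from $H_n$ to $\bigoplus_{k=0}^nE^{\le k}$. For $\xi\in W'$ consider the multivalued function
\[
f_{\xi,\bx}(z)=F\bigl(\xi,z^{L(0)}\bu,\bx(1/z);z\bigr),
\]
continued from the branch with real logarithms on $1<z<2$. Define three order functions on $H_n$ by
\begin{gather*}
\nu'(\bx)=\min_j\bigl(\nu_{\Phi_\bu}(x_{\bullet j})+j\bigr),\qquad
\nu''(\bx)=\min_i\bigl(\nu_{\Phi_m^{\oplus p}}(x_{i\bullet})+i\bigr),\\
\nu(\bx)=\min\{a\mid f_{\xi,\bx}\ne0\text{ for some }\xi\in W'_{h+a}\}.
\end{gather*}

We first show that
\begin{equation}\label{zero}
\nu\ge\nu'+\nu''-n-C
\end{equation}
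with $C$ independent of $n$ and $\bu$. Let $\xi\in W'_{h+a}$ and suppose that $f=f_{\xi,\bx}\ne0$. Note that $z^{-L(0)}\bx(1/z)=\sum_jz^{j-n-h}x_{\bullet j}$. By (\ref{scale}) and (\ref{at0}), every branch of $f$ near $0$ has the form
\[
\sum_jz^{j-n-h}\langle\xi,\cY^0(m,1)z^{L(0)}\Phi_\bu(x_{\bullet j})\rangle.
\]
So its exponents are at least $e_0=\nu'(\bx)-n$. By (\ref{scale}) and (\ref{atinf}), every branch near $\infty$ has the form
\[
\sum_iz^{-i}\sum_{k=1}^p\langle\xi,z^{L(0)}\cY^\infty(u_k,1)z^{-L(0)}\Phi_m(x_{i\bullet}^k)\rangle.
\]
So its exponents in $1/z$ are at least $e_\infty=\nu''(\bx)-a$. By (\ref{at1}), every branch near $1$ has the form
\[
\sum_{k=1}^p\langle\xi,\cY^1(\cY_{X,M}(z^{L(0)}\theta u_k,z-1)m,1)\,\bx(1/z)^k\rangle,
\]
where $z^{L(0)}$ is the principal branch and $\theta\in\End_\C(X_{\le s})$ is a power of $e^{2\pi iL(0)}$. Its exponents are at least $e_1=\lambda-s-\wt m$, where $\lambda$ is a lower bound for the weights of $X\boxtimes M$. The last expression is bilinear in $(\cY^1,\theta)$, and the space of all $\cY^1$ is isomorphic to $\End_V(W)$. Hence the branches of $f$ span a space of dimension at most
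\[
R=\dim\End_V(W)\cdot(\dim X_{\le s})^2.
\]
Lemma \ref{fuchs} now gives (\ref{zero}) with $C=(R-1)/2-e_1$.

Next we bound $\Sigma(H_n,\nu)$ from below. Set
\[
K_n=\sum_{k=0}^n(n-k)D_k,\qquad G_n=\sum_{k=0}^n\sum_{r=0}^kr\dim E(r).
\]
If we sum $i$, $j$ and $n-i-j$ over all $i+j\le n$ with weights $\dim E(n-i-j)$, we get $K_n$, $K_n$ and $G_n$ respectively. Thus $n\dim H_n=2K_n+G_n$. The two isomorphisms above give
\[
\Sigma(H_n,\nu')=\sum_{k=0}^ns_k(\Phi_\bu)+G_n+K_n,\qquad
\Sigma(H_n,\nu'')=\sum_{k=0}^np\,s_k(\Phi_m)+G_n+K_n.
\]
By (\ref{zero}) and Lemma \ref{flags}(1),
\begin{equation}\label{lower}
\Sigma(H_n,\nu)\ge\sum_{k=0}^n\bigl(s_k(\Phi_\bu)+p\,s_k(\Phi_m)-CD_k\bigr)+G_n.
\end{equation}

Finally we bound it from above. Write $\Psi=\Psi_{\bu,z_0}$. The evaluation $\bx\mapsto\bx(1/z_0)$ maps $H_n$ onto $E^{\le n}$. Its kernel contains $(z_0t-1)H_{n-1}$, and equals it by a count of dimensions. Multiplication by $z_0t-1$ multiplies $f_{\xi,\bx}$ by $z_0/z-1$, so it preserves $\nu$. Also $f_{\xi,\bx}(z_0)=\langle\xi,\Psi(\bx(1/z_0))\rangle$, so $\nu_\Psi(\bx(1/z_0))\ge\nu(\bx)$. By Lemma \ref{flags}(2) and induction on $n$,
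\[
\Sigma(H_n,\nu)\le\sum_{k=0}^n\Sigma(E^{\le k},\nu_\Psi)=\sum_{k=0}^ns_k(\Psi)+G_n.
\]
Comparing this with (\ref{lower}) completes the proof.
\end{proof}

We now let $z_0$ tend to $1$. The following lemma allows us to reach every vector of $X\boxtimes M$ in the limit.

\begin{lemma}\label{dense}
For each $b\in\R$, the projections of the vectors $\cY_{X,M}(u,1)m$, $u\in X$, fill up $(X\boxtimes M)_{\le b}$.
\end{lemma}

\begin{proof}
Write $\cY=\cY_{X,M}$ and let $K=\{\xi\in(X\boxtimes M)'\mid\langle\xi,\cY(X,1)m\rangle=0\}$. We must show that $K=0$. For $v\in V$ and $i,k\in\Z$ the Jacobi identity gives
\[
\sum_{j\ge0}\binom ij\cY(v_{k+j}u,1)=\sum_{j\ge0}(-1)^j\binom kj\bigl(v_{i+k-j}\cY(u,1)-(-1)^k\cY(u,1)v_{i+j}\bigr).
\]
Fix $i$ such that $v_{i+j}m=0$ for all $j\ge0$, and let $v_n^*$ be the transpose of $v_n$. For $\xi\in K$ and every $k$ we get $\sum_j(-1)^j\binom kjv^*_{i+k-j}\xi\in K$. Since $v_n^*\xi=0$ for $n\ll0$, induction on $k$ shows that $v_n^*K\subset K$ for all $n$. The identity with $k=0$ and arbitrary $i$ now shows that $\{m'\in M\mid\langle K,\cY(X,1)m'\rangle=0\}$ is a submodule. It contains $m$, so it is $M$. As the coefficients of $\cY$ span $X\boxtimes M$, we get $K=0$.
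\end{proof}

\begin{proposition}\label{super}
For each $\bw\in(X\boxtimes M)^p$ there are $\bu\in X^p$ and a constant $C$ such that
\[
\Delta_q(\Phi_\bw)\ge\Delta_q(\Phi_\bu)+\Delta_q(\Phi_m)-C\qquad(0<q<1).
\]
\end{proposition}

\begin{proof}
Choose $b$ such that all $w_j$ lie in $(X\boxtimes M)_{\le b}$. By Lemma \ref{dense} there are $s$ and a linear map $\phi:(X\boxtimes M)_{\le b}\to X_{\le s}$ such that $\cY_{X,M}(\phi(w),1)m-w$ has components only in weights greater than $b$. By (\ref{scale}), for $0<\epsilon<1$,
\[
\cY_{X,M}(\epsilon^{L(0)+\wt m}\phi(w),\epsilon)m=\epsilon^{L(0)}\cY_{X,M}(\phi(w),1)m.
\]
Hence there is $\eta>0$ such that, for fixed $\xi\in W'$, $x\in N$ and $w\in(X\boxtimes M)_{\le b}$,
\begin{equation}\label{approx}
F(\xi,\epsilon^{L(0)+\wt m}\phi(w),m,x;1+\epsilon)=\langle\xi,\cY_{X\boxtimes M,N}(\epsilon^{L(0)}w,1)x\rangle+O(\epsilon^{b+2\eta}).
\end{equation}
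Define $\bu(\epsilon)\in(X_{\le s})^p$ by
\[
u_j(\epsilon)=(1+\epsilon)^{-L(0)}\epsilon^{L(0)+\wt m}\phi(\epsilon^{-L(0)}w_j),
\]
and put $\Psi_\epsilon=\Psi_{\bu(\epsilon),1+\epsilon}$. In a fixed basis, the coordinates of $\epsilon^{-L(0)}w_j$ are $O(\epsilon^{-b-\eta})$. So (\ref{approx}) and linearity in $w$ show that every matrix coefficient of $\Psi_\epsilon$ tends to that of $\Phi_\bw$.

By Lemma \ref{shift}(3), choose $\bu\in(X_{\le s})^p$ which minimizes all $s_k(\Phi_\bu)$. Fix $n$ and take $\epsilon$ small. Lemma \ref{shift}(2) and Proposition \ref{twopoint} give
\[
\sum_{k=0}^ns_k(\Phi_\bw)\ge\sum_{k=0}^ns_k(\Psi_\epsilon)\ge\sum_{k=0}^n\bigl(s_k(\Phi_\bu)+p\,s_k(\Phi_m)-CD_k\bigr).
\]
Neither $\bu$ nor $C$ depends on $n$. Multiply the outer terms by $q^n$, sum over $n$, and divide by $(1-q)^{-1}\sum_kD_kq^k$.
\end{proof}

\section{The quantum dimensions}

We first prove an inequality which holds in every tame category.

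\begin{theorem}\label{ineq}
Let $L^1,\dots,L^k$ and $N$ be irreducible modules in a tame category. There is a constant $C$ such that
\[
\prod_{i=1}^k\frac{\chi_{L^i\boxtimes N}(q)}{\chi_N(q)}\ \ge\ q^C\,[L^1\boxtimes\cdots\boxtimes L^k:V]\qquad(0<q<1).
\]
\end{theorem}

\begin{proof}
Let $X=(\cdots(L^1\boxtimes L^2)\boxtimes\cdots)\boxtimes L^k$. We may assume that $p=[X:V]$ is positive. Choose submodules $A_1\subset B_1\subset A_2\subset\cdots\subset A_p\subset B_p$ of $X$ with $B_j/A_j\cong V$, and let $w_j\in B_j$ be a lift of the vacuum. By exactness, $B_j\boxtimes N$ is a submodule of $X\boxtimes N$.

If $x=(x^1,\dots,x^j,0,\dots,0)\in E$, then $\Phi_\bw(x)$ lies in $\overline{B_j\boxtimes N}$, and its image in $\overline{V\boxtimes N}=\overline N$ is $x^j$. So $\nu_{\Phi_\bw}(x)\le\nu_\iota(x^j)$, where $\iota:N\to\overline N$ is the inclusion. Applying Lemma \ref{flags}(2) to the maps $x\mapsto x^j$ for $j=p,\dots,1$, we get $s_n(\Phi_\bw)\le p\,s_n(\iota)=0$. Thus $\Delta_q(\Phi_\bw)\le0$.

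Choose nonzero homogeneous $m_i\in L^i$ for $i\ge2$. Applying Proposition \ref{super} $k-1$ times, we find $\bu\in(L^1)^p$ and $C$ such that
\[
\Delta_q(\Phi_\bu)+\sum_{i=2}^k\Delta_q(\Phi_{m_i})\le C.
\]
Since $q<1$, Lemma \ref{shift}(1) yields
\[
q^C\le q^{\Delta_q(\Phi_\bu)}\prod_{i=2}^kq^{\Delta_q(\Phi_{m_i})}\le\frac1p\prod_{i=1}^k\frac{\chi_{L^i\boxtimes N}(q)}{\chi_N(q)}.\qedhere
\]
\end{proof}

\begin{remark}
Taking $N=V$, $L^1=M'$ and $L^2=M$, we get $\liminf_{q\to1^-}\chi_M(q)/\chi_V(q)\ge1$ for every irreducible $M$. This does not require finitely many irreducible objects.
\end{remark}

\begin{theorem}\label{main}
Let $\cC$ be a tame category with finitely many irreducible objects, for example the category of all modules for a strongly finite $V$. Then $\qdim_VM$ exists for every $M\in\cC$, and
\[
\qdim_VM=\FPdim M.
\]
In particular $\qdim_V(M\boxtimes N)=\qdim_VM\cdot\qdim_VN$ for all $M,N\in\cC$.
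\end{theorem}

\begin{proof}
Write $d=\FPdim$, and let $\delta$ be the sum of $d(L)$ over all irreducible $L$. Take any sequence of values of $q$ tending to $1$. After passing to a subsequence, we may assume that one irreducible module $N$ maximizes $\chi_N(q)/d(N)$ along the whole sequence, and that the limits
\[
\rho_L=\lim\frac{\chi_L(q)/d(L)}{\chi_N(q)/d(N)}\in[0,1]
\]
exist for all irreducible $L$. Characters are additive on exact sequences. So for irreducible $M$,
\begin{equation}\label{kappa}
\kappa(M):=\lim\frac{\chi_{M\boxtimes N}(q)}{\chi_N(q)}=\sum_L[M\boxtimes N:L]\,\frac{d(L)}{d(N)}\,\rho_L\le d(M).
\end{equation}

For each $k$ there is an irreducible $L$ with $[M^{\boxtimes k}:L]\ge d(M)^k/\delta$. Since $\boxtimes$ is exact and $V$ is a quotient of $L\boxtimes L'$, we also have $[M^{\boxtimes k}\boxtimes L':V]\ge d(M)^k/\delta$. Apply Theorem \ref{ineq} to $M,\dots,M,L'$ and pass to the limit with $k$ fixed. This gives
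\[
\kappa(M)^k\,\delta\ge\kappa(M)^k\kappa(L')\ge d(M)^k/\delta.
\]
Letting $k\to\infty$ we see that equality holds in (\ref{kappa}). Thus $\rho_L=1$ for every composition factor $L$ of $M\boxtimes N$. By (\ref{trans}), $\rho_L=1$ for all irreducible $L$, including $V$. So $\chi_L(q)/\chi_V(q)\to d(L)$ along the subsequence. As the original sequence was arbitrary, $\qdim_VL=d(L)$. The general case follows by additivity.
\end{proof}

\begin{corollary}
In the setting of Theorem \ref{main}, the quantum dimension of a nonzero module $M$ is an algebraic integer $\ge1$. It equals $1$ if and only if $M$ is invertible under $\boxtimes$.
\end{corollary}

\begin{proof}
The first statement is a property of $\FPdim$, and it forces invertible modules to have dimension $1$. If $\qdim_VM=1$, the kernel of $M'\boxtimes M\to V$ has quantum dimension $0$, so it vanishes.
\end{proof}

\section{The vertex operator algebra $(V\otimes V)^{\Z_2}$}

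From now on $V$ is strongly finite. Let $\sigma$ be the transposition of the factors of $A=V\otimes V$, and let $U=A^{\langle\sigma\rangle}$. Then $U$ is of CFT type, simple \cite{DM} and $C_2$-cofinite \cite{A,Mi2}. The invariant bilinear form of $A$ is nonzero on $U$, so $U$ is self-dual. Thus $U$ is strongly finite, and Theorem \ref{main} applies to it. In this section $d=\qdim_U$.

Let $\cD$ be the category of modules for the commutative algebra $A$ in $\cC_U$. We use the following facts.

\begin{theorem}\label{twisted}
(1) \cite[Main Theorem 1 and \S2]{Mc1} We have $\cD=\cD_0\oplus\cD_1$, where $\cD_\epsilon$ is the category of grading-restricted generalized $\sigma^\epsilon$-twisted $A$-modules. This is a $\Z_2$-grading of the tensor category $(\cD,\boxtimes_A)$. The functor $\cF=A\boxtimes_U(\cdot):\cC_U\to\cD$ is monoidal and is left adjoint to restriction.

(2) \cite{BDM} There is an isomorphism $M\mapsto\widehat M$ from the category of weak $V$-modules to that of weak $\sigma$-twisted $A$-modules. The underlying space of $\widehat M$ is $M$, and its $L(0)$ operator is $\frac12L(0)+\frac c{16}$.
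\end{theorem}

By (2), $M\mapsto\widehat M$ is an equivalence $\cC_V\to\cD_1$, and $\chi_{\widehat M}(q)=q^{c/16}\chi_M(q^{1/2})$. So the irreducible objects of $\cD_1$ are the $\widehat{M^i}$, with projective covers $\widehat{P^i}$.

The irreducible objects of $\cD_0$ are the $M^i\otimes M^j$, and their projective covers are the $P^i\otimes P^j$. Indeed, each $B\in\cD_0$ is a direct sum of modules for the first factor, namely the generalized eigenspaces of the $L(0)$ of the second factor. Hence
\[
\Hom_A(P^i\otimes P^j,B)=\Hom_V(P^j,\Hom_V(P^i,B))
\]
is exact in $B$. It is one dimensional for $B=M^i\otimes M^j$ and zero for the other irreducible $B$.

\begin{lemma}\label{dims}
The limit $x=\lim_{q\to1^-}\chi_V(q^{1/2})/\chi_V(q)^2$ exists and is positive. For $V$-modules $M$ and $N$,
\[
d(M\otimes N)=2\qdim_VM\cdot\qdim_VN,\qquad d(\widehat M)=2x\qdim_VM.
\]
Moreover $\widehat V\cong\cF(T)$ for some nonzero $U$-module $T$.
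\end{lemma}

\begin{proof}
Since $V\ne\C\mathbf 1$ and $L(-1)$ is injective on $V_n$ for $n>0$, we have $V_n\neq0$ for all large $n$. So $\chi_V(q)\to\infty$, and
\[
\chi_U(q)=\tfrac12\bigl(\chi_V(q)^2+\chi_V(q^2)\bigr)\sim\tfrac12\chi_V(q)^2.
\]
Theorem \ref{main} for $U$ shows that $x=d(\widehat V)/2$ exists and is positive. The two formulas then follow from Theorem \ref{main} for $V$. In particular $d(A)=2$.

As a $U$-module, $\widehat V$ is the direct sum of the nonzero submodules $\bigoplus_nV_{2n}$ and $\bigoplus_nV_{2n+1}$. Let $T$ be one of them with $2d(T)\le d(\widehat V)$. By adjunction there is a nonzero map $\cF(T)\to\widehat V$, which is onto because $\widehat V$ is irreducible. Since $d(\cF(T))=2d(T)\le d(\widehat V)$, its kernel is zero.
\end{proof}

We now find $x$ by counting the global dimension, as is done for lattice vertex operator algebras in \cite[\S5]{DXY}.

\begin{proposition}\label{doubling}
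$\displaystyle\lim_{y\to0^+}\frac{Z_V(iy/2)}{Z_V(iy)^2}=x=\sqrt{\glob(V)}$.
\end{proposition}

\begin{proof}
The first equality is clear. Let $S^j$ run over the irreducible $U$-modules, with projective covers $Q^j$. Consider the real combination $R=\sum_jd(S^j)Q^j$ of projective modules. By rigidity $T\boxtimes_UQ^j$ is projective, and it contains $Q^k$ as a summand $[T'\boxtimes_US^k:S^j]$ times. So the coefficient of $Q^k$ in $T\boxtimes_UR$ is $d(T')d(S^k)=d(T)d(S^k)$. That is,
\begin{equation}\label{regular}
T\boxtimes_UR=d(T)R.
\end{equation}

For a $U$-module $Q$ let $\cF(Q)_\epsilon$ be the component of $\cF(Q)$ in $\cD_\epsilon$, and put $\gamma_\epsilon(Q)=d(\cF(Q)_\epsilon)$. Since $\cF(T)\in\cD_1$, we have isomorphisms of $U$-modules
\[
\cF(T\boxtimes_UQ)_1\cong\cF(T)\boxtimes_A\cF(Q)_0\cong T\boxtimes_U\cF(Q)_0.
\]
Thus $\gamma_1(T\boxtimes_UQ)=d(T)\gamma_0(Q)$. Together with (\ref{regular}) this gives $\gamma_1(R)=\gamma_0(R)$.

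By adjunction, $\cF(Q^j)$ is projective in $\cD$, and the projective cover $P(B)$ of an irreducible $B\in\cD$ occurs in it $\dim\Hom_U(Q^j,B)=[B:S^j]$ times. Therefore
\[
\gamma_\epsilon(R)=\sum_Bd(B)\,d(P(B)),
\]
where $B$ runs over the irreducible objects of $\cD_\epsilon$. By Lemma \ref{dims} and Theorem \ref{main},
\[
\gamma_0(R)=4\glob(V)^2,\qquad\gamma_1(R)=4x^2\glob(V).
\]
Hence $x^2=\glob(V)$.
\end{proof}

\section{Asymptotics of characters}

In this section we combine Proposition \ref{doubling} with the modular transformation of the characters.

\begin{theorem}\label{cardy}
Let $V$ be strongly finite and $M$ a nonzero $V$-module. There is $\eta>0$ such that, as $y\to0^+$,
\[
Z_M(iy)=\frac{\FPdim M}{\sqrt{\glob(V)}}\;e^{\pi\tilde c/12y}\bigl(1+O(e^{-\eta/y})\bigr).
\]
\end{theorem}

\begin{proof}
Theorem \ref{known}(3) with $\tau=i/y$ gives a convergent expansion
\begin{equation}\label{expansion}
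Z_M(iy)=\sum_aR_{M,a}(1/y)\,e^{\pi(c-24a)/12y}.
\end{equation}
Here $a$ runs over the weights of the irreducible modules, and the $R_{M,a}$ are polynomials of bounded degree. Taking the first nonzero term, we get
\[
Z_M(iy)=R_M(1/y)\,e^{\pi g_M/12y}\bigl(1+O(e^{-\eta/y})\bigr)
\]
with a nonzero polynomial $R_M$ and a number $g_M\le\tilde c$.

If $R_V$ has degree $k$ and leading coefficient $\alpha$, then $Z_V(iy/2)/Z_V(iy)^2\sim(2y)^k/\alpha$. By Proposition \ref{doubling}, $k=0$ and $\alpha=\glob(V)^{-1/2}$. Theorem \ref{main} then shows that $g_M=g_V$ and $R_M=\alpha\FPdim M$ for every nonzero $M$.

It remains to prove that $g_V\ge\tilde c$. Let $M^r$ have lowest weight $h_{\min}$. By Theorem \ref{known}(3) with $\tau=iy$,
\[
e^{\pi\tilde c/12y}\le Z_{M^r}(i/y)=\sum_jS_{rj}(iy)Z_{M^j}(iy)=O(e^{\pi g_V/12y}).\qedhere
\]
\end{proof}

In particular $\tilde c>0$, since $Z_V(iy)\to\infty$. Also, the vacuum character alone determines both $\tilde c$ and $\glob(V)$.

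\begin{corollary}
If $M$ is irreducible of lowest weight $h$, then as $n\to\infty$,
\[
\dim M_{h+n}\sim\frac{\FPdim M}{\sqrt{\glob(V)}}\left(\frac{\tilde c}{96n^3}\right)^{1/4}e^{2\pi\sqrt{\tilde cn/6}}.
\]
\end{corollary}

\begin{proof}
We use Ingham's theorem \cite{I} in the following form. Let $a_n\ge0$ be eventually nondecreasing, let $B>0$, and suppose that $\sum_na_ne^{-nt}\sim\lambda e^{B/t}$ as $t\to0$ in every sector $|\mathrm{Im}\,t|\le K\,\mathrm{Re}\,t$. Then
\[
a_n\sim\frac{\lambda B^{1/4}}{2\sqrt\pi}\,n^{-3/4}e^{2\sqrt{Bn}}.
\]
Take $a_n=\dim M_{h+n}$. The expansion (\ref{expansion}) holds for $\mathrm{Re}\,y>0$, and we have identified its first term. So the hypothesis on sectors holds with $B=\pi^2\tilde c/6$. A nonzero vector of weight $a$ killed by $L(-1)$ generates a finite dimensional module for $L(0),L(\pm1)$, in which the weight $-a$ occurs. Hence $L(-1)$ is injective on $M_a$ for $a>-h$, and $a_n$ is eventually nondecreasing.
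\end{proof}

If $V$ is rational, then $\sum_i|Z_{M^i}(\tau)|^2$ is modular invariant \cite{DLN}. The second part of the next result is a converse.

\begin{corollary}\label{rational}
Let $V$ be strongly finite, and put $\alpha_j=\lim_{y\to0^+}e^{-\pi\tilde c/12y}Z_{M^j}(iy)$.

(1) We have $\sum_{j=0}^l\alpha_j^2\le1$, with equality if and only if $V$ is rational.

(2) Suppose that $\sum_{j\in J}|Z_{M^j}(\tau)|^2$ is invariant under $\tau\mapsto-1/\tau$ for some nonempty $J\subset\{0,\dots,l\}$. Then $V$ is rational and $J=\{0,\dots,l\}$.
\end{corollary}

\begin{proof}
(1) By Theorem \ref{cardy},
\[
\sum_j\alpha_j^2=\frac{\sum_j(\FPdim M^j)^2}{\sum_j\FPdim M^j\cdot\FPdim P^j}\le1.
\]
Equality holds exactly when $P^j=M^j$ for all $j$, that is, when $\cC_V$ is semisimple. Every finitely generated weak $V$-module lies in $\cC_V$ by \cite[Lemma 2.4 and Theorem 2.7]{Mi1}. So $\cC_V$ is semisimple if and only if $V$ is rational.

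(2) We have $\sum_{j\in J}Z_{M^j}(iy)^2=\sum_{j\in J}Z_{M^j}(i/y)^2$. Multiplying by $e^{-\pi\tilde c/6y}$ and letting $y\to0^+$ gives
\[
\sum_{j\in J}\alpha_j^2=\sum_{j\in J}(\dim M^j_{h_{\min}})^2\in\Z.
\]
Every $\alpha_j$ is positive, so the left side is at least $1$. Both assertions now follow from (1).
\end{proof}

\begin{remark}
For the triplet algebra $\mathcal W(p)$, $p\ge2$, the character formulas in \cite{FGST} give $\tilde c=1$, and the numbers $\alpha_j$ are $s/\sqrt{2p^3}$ for $s=1,\dots,p$, each occurring twice. The vacuum module has $s=1$. So $\glob(\mathcal W(p))=2p^3$, which is the dimension of the restricted quantum group of $\mathfrak{sl}_2$, and $\sum_j\alpha_j^2=(p+1)(2p+1)/6p^2<1$. For a lattice vertex operator algebra $V_L$, Proposition \ref{doubling} gives $d(T)=x=\sqrt{|L^\circ/L|}$, in agreement with \cite{DXY}.
\end{remark}

\begin{thebibliography}{EGNO}

\bibitem[A]{A} T. Abe, $C_2$-cofiniteness of 2-cyclic permutation orbifold models, \emph{Comm. Math. Phys.} \textbf{317} (2013).

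\bibitem[BDM]{BDM} K. Barron, C. Dong and G. Mason, Twisted sectors for tensor product vertex operator algebras associated to permutation groups, \emph{Comm. Math. Phys.} \textbf{227} (2002).

\bibitem[BM]{BM} K. Bringmann and A. Milas, $W$-algebras, higher rank false theta functions, and quantum dimensions, \emph{Selecta Math.} \textbf{23} (2017).

\bibitem[CG]{CG} T. Creutzig and T. Gannon, Logarithmic conformal field theory, log-modular tensor categories and modular forms, arXiv:1605.04630.

\bibitem[CMW]{CMW} T. Creutzig, A. Milas and S. Wood, On regularised quantum dimensions of the singlet vertex operator algebra and false theta functions, arXiv:1411.3282.

\bibitem[DJX]{DJX} C. Dong, X. Jiao and F. Xu, Quantum dimensions and quantum Galois theory, \emph{Trans. Amer. Math. Soc.} \textbf{365} (2013).

\bibitem[DLN]{DLN} C. Dong, X. Lin and S.-H. Ng, Congruence property in conformal field theory, \emph{Algebra Number Theory} \textbf{9} (2015).

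\bibitem[DM]{DM} C. Dong and G. Mason, On quantum Galois theory, \emph{Duke Math. J.} \textbf{86} (1997).

\bibitem[DXY]{DXY} C. Dong, F. Xu and N. Yu, 2-permutations of lattice vertex operator algebras: Higher rank, arXiv:1602.05602.

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor Categories}, Amer. Math. Soc., 2015.

\bibitem[FW]{FW} G. Faltings and G. W\"ustholz, Diophantine approximations on projective spaces, \emph{Invent. Math.} \textbf{116} (1994).

\bibitem[FGST]{FGST} B. Feigin, A. Gainutdinov, A. Semikhatov and I. Tipunin, Modular group representations and fusion in logarithmic conformal field theories and in the quantum group center, \emph{Comm. Math. Phys.} \textbf{265} (2006).

\bibitem[H1]{H1} Y.-Z. Huang, Differential equations and intertwining operators, \emph{Commun. Contemp. Math.} \textbf{7} (2005).

\bibitem[H2]{H2} Y.-Z. Huang, Cofiniteness conditions, projective covers and the logarithmic tensor product theory, \emph{J. Pure Appl. Algebra} \textbf{213} (2009).

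\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor category theory I--VIII, arXiv:1012.4193 and its sequels.

\bibitem[I]{I} A. E. Ingham, A Tauberian theorem for partitions, \emph{Ann. of Math.} \textbf{42} (1941).

\bibitem[KLX]{KLX} V. Kac, R. Longo and F. Xu, Solitons in affine and permutation orbifolds, \emph{Comm. Math. Phys.} \textbf{253} (2005).

\bibitem[KL]{KL} Y. Kawahigashi and R. Longo, Noncommutative spectral invariants and black hole entropy, \emph{Comm. Math. Phys.} \textbf{257} (2005).

\bibitem[Le]{Le} S. Lentner, A conditional algebraic proof of the logarithmic Kazhdan--Lusztig correspondence, arXiv:2501.10735.

\bibitem[Mc1]{Mc1} R. McRae, Twisted modules and $G$-equivariantization in logarithmic conformal field theory, \emph{Comm. Math. Phys.} \textbf{383} (2021).

\bibitem[Mc2]{Mc2} R. McRae, Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras, arXiv:2611.17732.

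\bibitem[Mi1]{Mi1} M. Miyamoto, Modular invariance of vertex operator algebras satisfying $C_2$-cofiniteness, \emph{Duke Math. J.} \textbf{122} (2004).

\bibitem[Mi2]{Mi2} M. Miyamoto, $C_2$-cofiniteness of cyclic-orbifold models, \emph{Comm. Math. Phys.} \textbf{335} (2015).

\bibitem[S]{S} A. B. Shidlovskii, \emph{Transcendental Numbers}, de Gruyter, 1989.

\bibitem[WY]{WY} H. Wang and J. Yang, Equivalence between rationality and modular invariance under $C_2$-cofiniteness, arXiv:2610.36565.

\end{thebibliography}

\end{document}
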